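\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[dfn]{Remark}

\def\R{{\mathbb R}}
\def\Lie{{\mathcal L}}
\def\K{{\mathcal K}}
\def\kil{{\mathfrak k}}
\def\phi{\varphi}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Einstein collars with convex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth metric on a closed manifold of dimension $n\geq 3$ is induced on a strictly convex boundary component of an Einstein manifold with $\Ric=nk$ if and only if its scalar curvature is greater than $n(n-1)k$. The Einstein manifold is a collar. The proof is by convex integration inside the cone of positive definite tensors.

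This extends to all dimensions the realization of smooth surfaces of curvature greater than $k$ as convex surfaces in $3$-dimensional space forms. We also characterize the metrics of closed strictly convex Cauchy hypersurfaces in vacuum spacetimes.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Statement of the results}

Let $M$ be a closed connected manifold of dimension $n$. Unless otherwise stated, metrics are smooth. We call a hypersurface strictly convex if its second fundamental form is positive definite. For a boundary component, this refers to the outward normal.

Suppose that $M$ is a strictly convex hypersurface in an Einstein manifold with $\Ric=nk$, which is the Ricci curvature of a space of constant curvature $k$. By the Gauss equation, the induced metric has scalar curvature greater than $n(n-1)k$. We show that there is no other restriction, either on the metric or on the topology of $M$.

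\begin{thm}\label{thm:main}
Let $g$ be a Riemannian metric on a closed manifold $M$ of dimension $n\geq3$, and let $k\in\R$. The following are equivalent.
\begin{enumerate}
\item $\Scal_g>n(n-1)k$.
\item There is a smooth metric $G$ on $M\times[0,1]$ with $\Ric_G=nk\,G$, such that $M\times\{0\}$ is strictly convex and has induced metric $g$.
\end{enumerate}
\end{thm}

An Einstein $3$-manifold has constant curvature. So for $n=2$ the same statement is the smooth case of the general realization theorem completed by Fillastre, Izmestiev and Veronelli \cite[Theorem~1.4]{FIV}. For $k=0$ we get an extrinsic description of positive scalar curvature.

\begin{cor}
A metric on a closed manifold of dimension at least $3$ has positive scalar curvature if and only if it is induced on a strictly convex boundary component of a Ricci-flat manifold.
\end{cor}

For analytic metrics, the Einstein metric can be constructed on both sides.

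\begin{thm}\label{thm:analytic}
Let $g$ be a real analytic metric on $M$, $n\geq 3$, with $\Scal_g>n(n-1)k$. Then $(M,g)$ is isometric to an analytic strictly convex hypersurface in an Einstein manifold with $\Ric=nk$.
\end{thm}

Upper bounds on the scalar curvature correspond to Lorentzian signature.

\begin{thm}\label{thm:lorentz}
Let $g$ be a Riemannian metric on $M$, $n\geq3$. Then $(M,g)$ is isometric to a strictly convex Cauchy hypersurface in a globally hyperbolic spacetime with $\Ric=nk$ if and only if $\Scal_g<n(n-1)k$.
\end{thm}

The main step in the three proofs is to find the second fundamental form. For a symmetric $2$-tensor $K$ with eigenvalues $\kappa_i$, put $\sigma(K)=\sum_{i<j}\kappa_i\kappa_j$. We call $K$ \emph{admissible} if $\dv K=d\tr K$. The contracted Gauss and Codazzi equations ask for an admissible $K$ with prescribed $\sigma(K)$.

\begin{thm}\label{thm:constraints}
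Let $(M,g)$ be closed of dimension $n\geq3$ and let $f$ be a smooth positive function. Let $\bar K$ be a smooth, positive definite, admissible tensor with $\sigma(\bar K)>f$, for example a large constant multiple of $g$. Then there are smooth admissible tensors $K_j$ and a constant $C$ such that
$$\sigma(K_j)=f,\qquad C^{-1}g\leq K_j\leq Cg,$$
and $K_j$ converges to $\bar K$ weakly in $L^2$.
\end{thm}

Since $\sqrt\sigma$ is concave on positive definite tensors, the inequality $\sigma(\bar K)\geq f$ is necessary. Theorem~\ref{thm:constraints} is false for $n=2$. On the round sphere it would solve the Minkowski problem without the closing condition.

The theorem also shows that there is no uniqueness in Theorem~\ref{thm:main}, and no analogue of the Weyl estimate.

\begin{cor}\label{cor:unbounded}
For fixed $g$ and $k$ with $\Scal_g>n(n-1)k$, the total mean curvature of $M\times\{0\}$ in Theorem~\ref{thm:main} can be made arbitrarily large.
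\end{cor}

Theorem~\ref{thm:constraints} is proved in Section~\ref{sec:constraints}. We lower $\sigma(\bar K)$ to $f$ by adding rapid oscillations. The difficulty is convexity. As $\sigma$ decreases, the oscillations push the tensor towards the boundary of the positive cone, and it might reach the boundary before $\sigma$ reaches $f$. Lemma~\ref{lem:algebra} prevents this. It gives oscillations along which $\log\det K$ decreases at most $n^2$ times as fast as $\log\sigma(K)$. The other results are deduced in Section~\ref{sec:main}. Theorem~\ref{thm:main} needs a further argument there, because the Cauchy problem for Riemannian Einstein metrics is ill-posed.

\subsection{The Weyl problem and Einstein manifolds}

The first result of this kind is the solution of the Weyl problem.

\begin{thm}[{\cite{Nir,Pog}}]
A metric of positive curvature on the $2$-sphere is induced on a smooth strictly convex surface in $\R^3$.
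\end{thm}

Work of Alexandrov, Pogorelov, Gromov and Labourie, and finally the case of the torus in \cite{FIV}, led to the following statement. We refer to \cite{FIV} for the history and for non-smooth metrics.

\begin{thm}[{\cite{FIV}}]\label{thm:FIV}
A metric of curvature greater than $k$ on a closed surface is induced on a smooth strictly convex surface in a $3$-manifold of constant curvature~$k$.
\end{thm}

For $n\geq3$ one cannot keep an ambient space of constant curvature. The Gauss equation then determines the second fundamental form of a strictly convex hypersurface, and the Codazzi equation becomes a differential condition on $g$. Einstein manifolds are the natural substitute. The Weyl problem was studied in this setting by Schlenker \cite{Sch}, who obtained perturbative results. See Anderson \cite{And} and An and Huang \cite{AH} for the local theory of the related boundary value problems.

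Without convexity, the Campbell--Magaard theorem embeds a neighbourhood of any point of an analytic manifold as a hypersurface in an Einstein manifold, see \cite{DR}. A global analytic version, again without convexity, is claimed in \cite{Kat}; we do not use it. On a closed manifold one has to solve the constraint equations with the metric prescribed. This is closely related to the thin sandwich problem of general relativity, which Bartnik and Fodor \cite{BF} solved near a given non-degenerate solution. Once the constraints are solved, one has the following.

\begin{thm}[{\cite{Koi}, \cite[Section~2]{AMM}}]\label{thm:koiso}
Let $K$ be a smooth admissible tensor on $(M,g)$ with $2\sigma(K)=\Scal_g-n(n-1)k$. Then near $M\times\{0\}$ in $M\times\R$ there is a smooth metric $\bar G=dt^2+g_t$ with $g_0=g$ and $\partial_tg_t|_{t=0}=-2K$, such that $\Ric_{\bar G}-nk\bar G$ vanishes to infinite order at $t=0$. If $g$ and $K$ are analytic, then $\bar G$ can be taken analytic and Einstein.
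\end{thm}

Ammann, Moroianu and Moroianu \cite{AMM} deduce Theorem~\ref{thm:analytic} for metrics of constant scalar curvature, by taking for $K$ a multiple of $g$. They also show that for smooth $(g,K)$ an exact Einstein metric need not exist. This is why $K$ has to be modified in the proof of Theorem~\ref{thm:main}. The closest existence result we know for general smooth data concerns the boundary at infinity.

\begin{thm}[{\cite{GS}}]
Every conformal class on a closed manifold of dimension $n\geq3$ is the conformal infinity of a Poincar\'e--Einstein metric on a collar.
\end{thm}

One may think of it as the limit $k\to-\infty$ of Theorem~\ref{thm:main}.

The general scheme of Section~\ref{sec:constraints} is the convex integration of Nash \cite{Nash} and Gromov \cite{Gro}. High-frequency solutions of the constraints, in which the metric oscillates too, were constructed by Touati \cite{Tou}. The elliptic operator of Lemma~\ref{lem:linear} is of the type used in \cite{BF}. In Section~\ref{sec:main} we use DeTurck's gauge and a variant of the boundary conditions of \cite{And}. Inverses of the divergence with a control on supports are due to Mao and Tao \cite{MT}, among others.

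\subsection{Complete realizations?}

Our Einstein manifolds are collars, and in the generality of Theorem~\ref{thm:main} this cannot be avoided. A complete manifold with $\Ric\geq0$ and compact strictly convex boundary is compact. So $\mathbb{CP}^2$, which does not bound, is never the whole boundary of such a manifold. On the other hand, the torus in \cite{FIV} bounds a complete cusp. We do not know which metrics on the $n$-torus with $\Scal>-n(n-1)$ bound a complete Einstein cusp with convex boundary. We also say nothing about non-smooth metrics.

\section{Background}

\subsection{The constraint equations}

For a symmetric $2$-tensor $K$ on $(M,g)$, put $P(K)=(\tr K)g-K$. The linear map $P$ is self-adjoint and invertible. We have $2\sigma(K)=\langle P(K),K\rangle$, hence
\begin{equation}\label{eq:quadratic}
\sigma(K+D)=\sigma(K)+\langle P(K),D\rangle+\sigma(D).
\end{equation}
If $K>0$, then $P(K)>0$ and $\sigma(K)>0$. A tensor is admissible if and only if $\dv P(K)=0$.

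Put $\Lambda=n(n-1)k/2$. For a Riemannian metric $G$ in dimension $n+1$, let
$$E(G)=\Ric_G-\tfrac12\Scal_G\,G+\Lambda G.$$
This tensor is divergence free, and it vanishes if and only if $\Ric_G=nkG$. Consider a hypersurface with induced metric $g$, unit normal $\nu$ and second fundamental form $K=\nabla\nu$. The Gauss and Codazzi equations give
\begin{equation}\label{eq:GC}
E(\nu,\nu)=\sigma(K)-\tfrac12\Scal_g+\Lambda,\qquad E(\nu,\cdot)|_{TM}=-\dv P(K).
\end{equation}
If $E=0$, then $K$ is admissible and $\sigma(K)=\frac12\Scal_g-\Lambda$. For a spacelike hypersurface in a Lorentzian manifold, the last equation becomes $\sigma(K)=\Lambda-\frac12\Scal_g$. This proves that the curvature conditions in Theorems~\ref{thm:main} and~\ref{thm:lorentz} are necessary.

\subsection{Admissible tensors}

We identify vectors and covectors, and write $\Delta=\tr\nabla^2$. Let $\kil$ be the space of Killing fields of $g$. The divergence of a symmetric tensor is $L^2$-orthogonal to $\kil$. The operator $X\mapsto\dv\Lie_Xg$ is elliptic and self-adjoint, with kernel $\kil$. Let $\mathcal G$ be its Green operator, and put
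$$Q\omega=P^{-1}(\Lie_{\mathcal G\omega}\,g),\qquad \Pi K=K-Q\dv P(K).$$
Then $Q$ and $\Pi$ are pseudodifferential operators of order $-1$ and $0$, and $\Pi$ is a projection onto the admissible tensors. For a function $w$ we have $\dv P(\nabla^2w)=-\Ric(\nabla w)$. Therefore
\begin{equation}\label{eq:hess}
\Pi\nabla^2w=\nabla^2w+Q_0w,
\end{equation}
where $Q_0$ has order $0$.

For a non-zero covector $\xi$, let
$$W_\xi=\{D:\ P(D)\xi=0\}=\{D:\ D\xi=(\tr D)\xi\}.$$
These are the amplitudes of the oscillations in the direction $\xi$ which are admissible to leading order.

\subsection{The linearized constraints}

\begin{dfn}
A smooth tensor $K>0$ is non-degenerate if the equation $\Lie_Xg=NK$, for a smooth vector field $X$ and a smooth function $N$, implies $N=0$.
\end{dfn}

Let $D^\perp$ denote the component of $D$ which is pointwise orthogonal to $K$.

\begin{lem}\label{lem:linear}
Let $K>0$ be non-degenerate and $n\geq3$. Then $X\mapsto\dv(\Lie_Xg)^\perp$ is elliptic and self-adjoint, with kernel $\kil$. For every smooth function $z$ and every smooth $1$-form $\omega$ orthogonal to $\kil$, there is a smooth $D$ with
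$$\langle P(K),D\rangle=z,\qquad \dv P(D)=\omega.$$
\end{lem}

\begin{proof}
Up to a constant factor, the operator is $A^*A$ with $AX=(\Lie_Xg)^\perp$. The tensor $\xi\otimes X+X\otimes\xi$ has rank at most $2$, so it is never a non-zero multiple of $K$. Hence $A$ has injective symbol. Its kernel is $\kil$ by assumption.

For any $X$, the tensor $D=zK/(2\sigma(K))+P^{-1}(AX)$ satisfies the first equation. The second one prescribes $\dv AX$, with a right-hand side orthogonal to $\kil$.
\end{proof}

\section{Proof of Theorem~\ref{thm:constraints}}\label{sec:constraints}

On the bundle of positive definite tensors, define
$$s(K)=\log\sigma(K),\qquad \beta(K)=n^2\log\sigma(K)-\log\det K.$$
Their first and second derivatives along the fibres are denoted by primes. We will lower $s$ while keeping $\beta$ bounded from above. This gives a continuous solution, which we then replace by a smooth one.

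\subsection{A compact set of positive tensors}

Fix $s_0<\min\log f$ and $s_1>\max s(\bar K)$. Fix $b>\max\beta(\bar K)$, so large that $\beta<b$ on all the positive multiples of $g$ with $s_0\leq s\leq s_1$. Let
$$\K=\{K>0:\ s_0\leq s(K)\leq s_1,\ \beta(K)\leq b\}.$$

\begin{lem}\label{lem:compact}
The set $\K$ is compact.
\end{lem}

\begin{proof}
Let $\kappa_1\geq\dots\geq\kappa_n$ be the eigenvalues of $K$. We have $\kappa_i\leq\sqrt{\kappa_1\kappa_2}$ for $i\geq3$, and $\kappa_n\leq\sqrt{\kappa_1\kappa_2}\sqrt{\kappa_n/\kappa_1}$. As $n\geq3$,
$$\det K\leq\sigma(K)^{n/2}\sqrt{\kappa_n/\kappa_1}.$$
On $\K$, the determinant is bounded from below by a positive constant, hence so is $\kappa_n/\kappa_1$. The two bounds on $\sigma$ then bound the eigenvalues away from $0$ and $\infty$.
\end{proof}

\begin{lem}\label{lem:algebra}
Let $K>0$. There are a unit vector $\xi$ and a tensor $Z\in W_\xi$ such that, at $K$,
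$$s'(Z)=\beta'(Z)=0,\qquad s''(Z,Z)<0,\qquad \beta''(Z,Z)<0,$$
and $s'$ does not vanish identically on $W_\xi$. If $K$ is not a multiple of $g$, one can also arrange that $(s',\beta')\colon W_\xi\to\R^2$ is onto.
\end{lem}

\begin{proof}
Let $e_i$ be an orthonormal eigenbasis, with $\kappa_1\geq\dots\geq\kappa_n$. For a small angle $\alpha$, put
$$\xi=\sin\alpha\,e_1+\cos\alpha\,e_n,\quad e=\cos\alpha\,e_1-\sin\alpha\,e_n,\quad Z=e\otimes e_2+e_2\otimes e.$$
The tensor $Z$ is trace free and $Z\xi=0$, so $Z\in W_\xi$. Its diagonal entries in the eigenbasis vanish, so the first derivatives of $\sigma$ and $\det$ in the direction $Z$ vanish. For $\alpha=0$,
$$s''(Z,Z)=-\frac2{\sigma(K)},\qquad \beta''(Z,Z)=\frac2{\kappa_1\kappa_2}-\frac{2n^2}{\sigma(K)}.$$
Both are negative, because $\sigma(K)\leq\binom n2\kappa_1\kappa_2$. They remain negative for small~$\alpha$.

The space $W_\xi$ contains
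$$A_1=\xi\otimes\xi\quad\text{and}\quad A_2=e_1\otimes e_1-e_2\otimes e_2+e_n\otimes e_n,$$
and $s'(A_1)>0$. Put $v_i=(\tr K-\kappa_i,\ 1/\kappa_i)\in\R^2$. The differential of $(\sigma,\log\det)$ sends $A_1$ to $\sin^2\!\alpha\,v_1+\cos^2\!\alpha\,v_n$ and $A_2$ to $v=v_1-v_2+v_n$. The second coordinate of $v$ is positive. If $\kappa_1>\kappa_n$, then
$$\kappa_1\kappa_n\det(v_1,v_n)=(\kappa_1-\kappa_n)(\tr K-\kappa_1-\kappa_n)>0.$$
So the segment $[v_1,v_n]$ meets the line $\R v$ in at most one point. Hence the images of $A_1$ and $A_2$ are independent for all small $\alpha\neq0$.
\end{proof}

\subsection{Corrugations}

Let $S^1=\R/2\pi\mathbb Z$.

\begin{lem}\label{lem:loops}
Every point of $\K$ has a neighbourhood $U$ in the bundle of positive definite tensors with the following property. There are $a_0>0$, a smooth function $\phi$ on $M$ without critical points on the projection of $U$, and a smooth map $\gamma$ on $U\times[-a_0,a_0]\times S^1$, such that for $K\in U$ above $x\in M$:
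\begin{enumerate}
\item $\gamma(K,a,\theta)\in W_{d\phi(x)}$, $|\gamma|\leq C|a|$, and $\int_{S^1}\gamma\,d\theta=0$;
\item $K+\gamma>0$ and $s(K+\gamma)=s(K)-a^2$;
\item if $\beta(K)<b$, then $\beta(K+\gamma)<b$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K_0\in\K$ lie above $x_0$. If $\beta(K_0)<b$, put $F=s$. If $\beta(K_0)=b$, put $F=(s,\beta)$. In the second case $K_0$ is not a multiple of $g$, by the choice of $b$. Take $\xi$ and $Z$ from Lemma~\ref{lem:algebra}, and $\phi$ with $d\phi(x_0)=\xi$. In both cases the restriction of $F'$ to $W_{d\phi}$ is onto near $K_0$. So it has a right inverse $A$ depending smoothly on $K$, and $Z$ extends to a smooth section of its kernel.

We look for $\gamma=aZ\cos\theta+a^2Ay$. The expression
$$a^{-2}\big(F(K+aZ\cos\theta+a^2Ay)-F(K)\big)$$
extends smoothly to $a=0$, where it equals $y+\frac12F''(Z,Z)\cos^2\theta$. By the implicit function theorem, for small $a$ and for $c$ in a fixed bounded set, it takes the value $c$ at a smooth $y=y(K,a,\theta,c)$. At $a=0$, the mean of $y$ over $\theta$ is $c-\frac14F''(Z,Z)$. A second application of the theorem gives a smooth $c(K,a)$ for which this mean vanishes. We obtain
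$$F(K+\gamma)=F(K)+a^2c(K,a),\qquad c(K,0)=\tfrac14F''(Z,Z).$$
All the components of $c$ are negative for $K$ near $K_0$ and $a$ small. Let $c_1$ be the first one, and take $a\sqrt{-c_1}$ as the new parameter $a$. This gives (1) and~(2). In the second case $\beta(K+\gamma)\leq\beta(K)$, which gives (3). In the first case (3) holds by continuity, if $U$ and $a_0$ are small.
\end{proof}

\begin{prp}\label{prp:stage}
There are constants $\eta,C_0,m>0$, depending only on $\K$, with the following property. Let $K$ be smooth and admissible, with values in $\K$ and with $\beta(K)<b$. Let $\rho$ be a smooth function with $0<\rho\leq\eta$. Then for all large $\lambda$ there is a smooth admissible tensor $K_\lambda>0$ such that
\begin{enumerate}
\item $\beta(K_\lambda)<b$ and $\|K_\lambda-K\|_{C^0}\leq C_0\sqrt{\max\rho}$;
\item $\|s(K_\lambda)-s(K)+\rho\|_{C^0}=O(\lambda^{-1})$ and $\|K_\lambda\|_{C^1}=O(\lambda^m)$;
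\item $K_\lambda\to K$ in $H^{-1}$ as $\lambda\to\infty$.
\end{enumerate}
If $\rho$ depends smoothly on a parameter in a compact ball, then so does $K_\lambda$, and the estimates are uniform.
\end{prp}

\begin{proof}
Cover $\K$ by open sets $U'_j\Subset U_j$, $1\leq j\leq J$, where the $U_j$ are given by Lemma~\ref{lem:loops}, with maps $\phi_j$ and $\gamma_j$. Choose smooth functions $\chi_j$ with compact support in $U'_j$ such that $\sum\chi_j^2=1$ on $\K$. Put $a_j=\chi_j(K)\sqrt\rho$, a smooth function on $M$.

Define tensors $\Gamma_j(x,\theta_1,\dots,\theta_j)$ by
$$\Gamma_0=K,\qquad \Gamma_j=\Gamma_{j-1}+D_j,\qquad D_j=\gamma_j(\Gamma_{j-1},a_j,\theta_j),$$
with $D_j=0$ where $K(x)\notin U'_j$. By induction $|\Gamma_{j}-K|\leq C\sqrt\rho$. So if $\eta$ is small, $\Gamma_{j-1}$ lies in $U_j$ wherever $K$ lies in $U'_j$, and $D_j$ is well defined and smooth. By Lemma~\ref{lem:loops},
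$$\Gamma_J>0,\qquad s(\Gamma_J)=s(K)-\rho,\qquad \beta(\Gamma_J)<b$$
on the compact manifold $M\times(S^1)^J$.

Let $\lambda_j=\lambda^{8^j}$ for $0\leq j\leq J$. A superscript $\lambda$ will mean that we substitute $\theta_j=\lambda_j\phi_j(x)$ for all $j$. Put $K_\lambda=\Pi\Gamma_J^\lambda$. As $K$ is admissible,
$$K_\lambda-\Gamma_J^\lambda=\sum_jR_j,\qquad R_j=(\Pi-1)D_j^\lambda=-Q\dv P(D_j^\lambda).$$
Fix $q>2n$. Since $D_j$ takes its values in $W_{d\phi_j}$, the term of order $\lambda_j$ in $\dv P(D_j^\lambda)$ vanishes. Hence $\|R_j\|_{W^{1,q}}=O(\lambda_{j-1})$.

Next, $D_j$ has mean zero in $\theta_j$. Let $\hat D_j$ be its primitive in $\theta_j$ with mean zero. Let $V$ be a vector field with $V\phi_j=1$ on the support of $a_j$. Then
$$D_j^\lambda=\lambda_j^{-1}\nabla_V\hat D_j^\lambda+O(\lambda_{j-1}/\lambda_j).$$
So $D_j^\lambda$ and $R_j$ are $O(\lambda_{j-1}/\lambda_j)$ in $W^{-1,q}$. This gives (3). By interpolation and the Sobolev embedding $H^{1/2,q}\subset C^0$,
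$$\|R_j\|_{C^0}\leq C\|R_j\|_{W^{-1,q}}^{1/4}\|R_j\|_{W^{1,q}}^{3/4}=O(\lambda_{j-1}\lambda_j^{-1/4})=O(\lambda^{-1}).$$
This gives the positivity of $K_\lambda$, (1), and the first part of (2). Finally $\|K_\lambda\|_{C^1}\leq C\|\Gamma_J^\lambda\|_{C^2}=O(\lambda_J^2)$, so we can take $m=2\cdot8^J$. The last assertion is clear from the construction.
\end{proof}

\subsection{A continuous solution}

Let us call \emph{supersolution} a smooth admissible tensor $K>0$ with $\log f<s(K)<s_1$ and $\beta(K)<b$. Thus $\bar K$ is a supersolution.

\begin{lem}\label{lem:continuous}
For every $\epsilon>0$ there is a sequence of supersolutions $K^{i}$, at distance less than $\epsilon$ from $\bar K$ in $H^{-1}$, which converges uniformly to a continuous tensor $K^\infty$ with values in $\K$ and with $\sigma(K^\infty)=f$.
\end{lem}

\begin{proof}
Put $K^0=\bar K$. Given $K^i$, let $e_i=s(K^i)-\log f$ and $\mu_i=\max e_i$. Apply Proposition~\ref{prp:stage} with $\rho=\min(1/2,\eta/\mu_i)\,e_i$. For $\lambda$ large, we obtain a supersolution $K^{i+1}$ such that
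$$\mu_{i+1}\leq\mu_i-\tfrac12\min(\mu_i/2,\eta),\qquad \|K^{i+1}-K^i\|_{C^0}\leq C_0\sqrt{\mu_i},$$
and $\|K^{i+1}-K^i\|_{H^{-1}}<2^{-i-2}\epsilon$. The number $\eta$ does not depend on $i$. So after finitely many steps $\mu_{i+1}\leq\frac34\mu_i$, and the sequence converges uniformly.
\end{proof}

\subsection{Construction of smooth solutions}

\begin{prp}\label{prp:smooth}
The tensor $K^\infty$ is a uniform limit of smooth admissible tensors with $\sigma=f$.
\end{prp}

This proves Theorem~\ref{thm:constraints}. Indeed, let $\epsilon\to0$ in Lemma~\ref{lem:continuous}. We get smooth solutions with values in a fixed compact neighbourhood of $\K$ in the positive cone. They converge to $\bar K$ in $H^{-1}$, hence weakly in $L^2$.

\begin{proof}
We apply Proposition~\ref{prp:stage} once more, and remove the error by adding a tensor $\Pi\nabla^2w$. Fix $p=2n(m+1)$.

\emph{The linear equation.} For a continuous tensor $K>0$, let
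$$L_Kw=\langle P(K),\Pi\nabla^2w\rangle.$$
By \eqref{eq:hess}, this is a compact perturbation of a scalar elliptic operator with continuous coefficients. By the $W^{2,p}$ estimate \cite[Theorem~9.11]{GT} and a homotopy to the Laplacian, $L_K\colon W^{2,p}\to L^p$ is Fredholm of index $0$. Choose smooth functions $\psi_1,\dots,\psi_l$ forming a basis of a complement of the range of $L_{K^\infty}$, and a closed complement $\mathcal W$ of its kernel. For $v\in\R^l$, write $v\cdot\psi=\sum v_i\psi_i$. The map
$$\mathcal W\times\R^l\to L^p,\qquad (w,v)\mapsto F=L_Kw-v\cdot\psi$$
is invertible for $K=K^\infty$. So it is invertible, with a uniform bound, for $K$ in a $C^0$-neighbourhood $\mathcal N$ of $K^\infty$. We may assume that the $W^{2,p}$ estimate is also uniform on $\mathcal N$.

Let $K\in\mathcal N$ be smooth, with $\|K\|_{C^1}\leq\ell$ and $\ell\geq1$. Differentiating the equation along finitely many vector fields, we get
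$$\|w\|_{W^{3,p}}\leq C\big(\|F\|_{W^{1,p}}+\ell\|F\|_{L^p}\big).$$
Introduce the norm $\|F\|_*=\|F\|_{L^p}+\ell^{-1}\|\nabla F\|_{L^p}$, and put $D=\Pi\nabla^2w$. Then
\begin{equation}\label{eq:inverse}
\|D\|_*+|v|\leq C\|F\|_*.
\end{equation}
The Gagliardo--Nirenberg inequality gives $\|D\|_{C^0}\leq C\ell^{n/p}\|D\|_*$. Hence
\begin{equation}\label{eq:product}
\|\sigma(D)-\sigma(D')\|_*\leq C\ell^{n/p}\big(\|D\|_*+\|D'\|_*\big)\|D-D'\|_*.
\end{equation}
These constants do not depend on $K$ or $\ell$.

\emph{The non-linear equation.} Fix a large $i$. For $c\in\R^l$, put $f_c=f+c\cdot\psi$ and $\rho_c=s(K^i)-\log f_c$. There is $\delta>0$ such that $0<\rho_c\leq2\mu_i\leq\eta$ for $|c|\leq\delta$. Proposition~\ref{prp:stage}, applied to $K^i$ and $\rho_c$, gives tensors $K_{\lambda,c}$. If $i$ is large, they are as close to $K^\infty$ in $C^0$ as we wish, and in particular they belong to $\mathcal N$.

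Take $\ell=\lambda^{m+1}$, so that $\ell^{n/p}=\lambda^{1/2}$. By Proposition~\ref{prp:stage}(2), the error $F_0=f_c-\sigma(K_{\lambda,c})$ satisfies $\|F_0\|_*=O(\lambda^{-1})$. Consider the equation
$$L_{K_{\lambda,c}}w-v\cdot\psi=F_0-\sigma(\Pi\nabla^2w).$$
It is a fixed point equation for its left-hand side $F$. By \eqref{eq:inverse} and \eqref{eq:product}, for large $\lambda$ the corresponding map sends a ball $\|F\|_*\leq C\lambda^{-1}$ into itself, with Lipschitz constant $O(\lambda^{-1/2})$. So there is a solution $(w,v)$, continuous in $c$, with $|v|=O(\lambda^{-1})$ and $\|\Pi\nabla^2w\|_{C^0}=O(\lambda^{-1/2})$. By \eqref{eq:quadratic},
$$\sigma(K_{\lambda,c}+\Pi\nabla^2w)=f+\big(c+v(c)\big)\cdot\psi.$$
For large $\lambda$, the map $c\mapsto-v(c)$ sends the ball $|c|\leq\delta$ into itself. By Brouwer's theorem it has a fixed point. For this $c$, the tensor $K=K_{\lambda,c}+\Pi\nabla^2w$ is admissible and close to $K^\infty$, and $\sigma(K)=f$.

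\emph{Regularity.} We have $w\in W^{3,p}\subset C^{2,\alpha}$ for some $\alpha>0$, and
$$\sigma(\nabla^2w+Q_0w+K_{\lambda,c})=f.$$
This equation is elliptic because $P(K)>0$, and $Q_0w$ is as regular as $w$. By Schauder theory, $w$ is smooth.
\end{proof}

\subsection{Non-degeneracy}

\begin{lem}\label{lem:nondeg}
In Theorem~\ref{thm:constraints}, $K_j$ is non-degenerate for all large $j$.
\end{lem}

\begin{proof}
Otherwise, along a subsequence, $\Lie_{X_j}g=N_jK_j$ with $\|N_j\|_{L^2}=1$ and $X_j$ orthogonal to $\kil$. By Korn's inequality, $X_j$ is bounded in $H^1$.

The variation of the scalar curvature in the direction $h$ is
$$-\dv\dv P(h)-\langle\Ric,h\rangle.$$
For $h=\Lie_{X_j}g$ it equals $X_j\Scal_g$. As $K_j$ is admissible, we get
$$\dv\big(P(K_j)\nabla N_j\big)=-X_j\Scal_g-N_j\langle\Ric,K_j\rangle.$$
The tensors $P(K_j)$ are uniformly positive. Multiplying by $N_j$ and integrating, we see that $N_j$ is bounded in $H^1$. So we may assume that $N_j\to N$ and $X_j\to X$ in $L^2$, with $\|N\|_{L^2}=1$.

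The tensors $D_j=K_j-\bar K$ are admissible, uniformly bounded, and tend weakly to $0$. Hence
$$\langle P(K_j),D_j\rangle=2\big(f-\sigma(\bar K)\big)-\langle P(\bar K),D_j\rangle$$
tends weakly to $2(f-\sigma(\bar K))$. For every smooth function $\chi$,
$$\int\chi N_j\langle P(K_j),D_j\rangle=\int\chi\langle\Lie_{X_j}g,P(D_j)\rangle=-2\int P(D_j)(X_j,\nabla\chi)\longrightarrow0.$$
Therefore $N(f-\sigma(\bar K))=0$. As $\sigma(\bar K)>f$, this gives $N=0$, a contradiction.
\end{proof}

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:analytic} and \ref{thm:lorentz}}\label{sec:main}

\subsection{The Lorentzian and the analytic cases}

\begin{proof}[Proof of Theorem~\ref{thm:lorentz}]
Apply Theorem~\ref{thm:constraints} with $f=\Lambda-\frac12\Scal_g$. We get a smooth solution $(g,K)$ of the vacuum constraints with cosmological constant $\Lambda$, with $K>0$. By the theorem of Choquet-Bruhat \cite{CB}, it is induced on a Cauchy hypersurface of a globally hyperbolic vacuum spacetime.
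\end{proof}

From now on, $f=\frac12\Scal_g-\Lambda>0$. By Theorem~\ref{thm:constraints} and Lemma~\ref{lem:nondeg}, there is a smooth, non-degenerate, admissible $K>0$ with $\sigma(K)=f$.

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
For $K'$ close to $K$ in $C^{1,\alpha}$, a function $N\in C^{1,\alpha}$, and a vector field $X\in C^{2,\alpha}$ orthogonal to $\kil$, put
$$D=P^{-1}\big((\Lie_Xg)^\perp\big),\qquad K''=(1+N)K'+D,$$
where $\perp$ refers to $K'$. Consider the map
$$(X,N)\mapsto\big(\dv P(K''),\ \sigma(K'')-f\big)\in(C^{0,\alpha}\cap\kil^\perp)\times C^{1,\alpha}.$$
We have $\sigma(K'')=(1+N)^2\sigma(K')+\sigma(D)$. For $K'=K$ the map vanishes at $(0,0)$, and its differential there is
$$(X,N)\mapsto\big(\dv(\Lie_Xg)^\perp+\dv(NP(K)),\ 2fN\big).$$
This is an isomorphism by Lemma~\ref{lem:linear}. So the map has a small zero for every $K'$ close to $K$.

Choose $K'$ analytic. The equation $\sigma(K'')=f$ expresses $N$ as an analytic function of the point and of the $1$-jet of $X$. Then $\dv P(K'')=0$ is an analytic second order system for $X$. It is elliptic, because its symbol is close to that of Lemma~\ref{lem:linear}. By Morrey's theorem \cite[Chapter~6]{Mor}, $X$ is analytic. So $K''$ is analytic and positive definite, and Theorem~\ref{thm:koiso} applies.
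\end{proof}

\subsection{The smooth case}

Theorem~\ref{thm:main} is a consequence of the following result. So is Corollary~\ref{cor:unbounded}, if one takes for $\bar K$ a large multiple of $g$.

\begin{prp}\label{prp:collar}
Let $K>0$ be smooth, non-degenerate and admissible, with $\sigma(K)=\frac12\Scal_g-\Lambda$. Then there is a smooth metric $G$ with $E(G)=0$ on a collar $M\times[0,\epsilon]$, which induces $g$ on $M\times\{0\}$. The second fundamental form of $M\times\{0\}$ can be taken arbitrarily close to $K$ in $C^0$.
\end{prp}

Let $\bar G=dt^2+g_t$ be given by Theorem~\ref{thm:koiso}, on $\Omega=M\times[0,\delta]$. Then $\bar E=E(\bar G)$ is \emph{flat}, that is, it vanishes to infinite order at $t=0$. We fix $\delta$ so small that $\partial_tg_t<0$ on $\Omega$, and that the Dirichlet problem for $\Delta+\Ric$ on $1$-forms of $(\Omega,\bar G)$ is uniquely solvable. The latter is possible by the Poincar\'e inequality.

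We regard $\bar E$ as a source, and we will deform it to a source which vanishes near $t=0$. In this way all the analysis takes place on the fixed manifold $\Omega$.

Fix an integer $r>n+4$. Let $\dot H^j$ be the space of tensors on $\Omega$ whose extension by zero to $t<0$ is of class $H^j$. The tensors vanishing near $t=0$ are dense in $\dot H^j$. We regard $E(G)$ and the sources below as contravariant tensors. A linear operator is \emph{causal} if, for every $\epsilon$, it preserves the property of vanishing for $t<\epsilon$.

\subsection{Divergence free sources}

\begin{lem}\label{lem:causal}
For $G$ close to $\bar G$ in $H^{r+2}$, there is a bounded causal operator $S_G$, from vector fields in $\dot H^{r-1}$ to symmetric tensors in $\dot H^r$, such that $\dv_GS_G=1$. It depends smoothly on $G$.
\end{lem}

\begin{proof}
On $\R\times\R^n$, with $x^0=t$, put $A=(1-\Delta_x)^{1/2}$ and
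$$RY(t)=\int_{-\infty}^te^{-(t-t')A}Y(t')\,dt'.$$
Then $R=(\partial_t+A)^{-1}$ is causal, and the Fourier transform shows that it maps $H^j$ to $H^{j+1}$. The same holds for $w^0=R$ and $w^i=-\partial_iA^{-1}R$, $1\leq i\leq n$. These operators commute, and $\partial_aw^a=1-A^{-1}R$. Put
$$(SY)^{ab}=w^aY^b+w^bY^a-w^aw^b\partial_cY^c.$$
Then $S$ gains one derivative, and
$$\partial_a(SY)^{ab}=Y^b-A^{-1}R\big(Y^b-w^b\partial_cY^c\big).$$
By causality, $SY$ on $t\leq\delta$ depends only on $Y$ on $t\leq\delta$.

Take a partition of unity $\chi_i$ on $M$ subordinate to charts, and cut-off functions $\tilde\chi_i$ in the same charts, equal to $1$ on the support of $\chi_i$. Put $S_0=\sum\tilde\chi_iS\chi_i$. In coordinates, $\dv_G$ differs from $T\mapsto\partial_aT^{ab}$ by terms of order $0$. So $\dv_GS_0=1+\mathcal E$, where $\mathcal E$ is causal and maps $\dot H^j$ to $\dot H^{j+1}$ for $0\leq j\leq r-1$.

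We claim that if $Y+\mathcal EY=0$ for $t<\epsilon$, then $Y=0$ for $t<\epsilon$. Suppose that $Y=0$ for $t<t_0$, where $0\leq t_0<\epsilon$. Let $Y_\tau$ be the restriction of $Y$ to $t<t_0+\tau\leq\epsilon$, extended by zero. On that region $Y=-\mathcal EY_\tau$. By the Poincar\'e inequality, $\|Y_\tau\|_{L^2}\leq C\tau\|Y_\tau\|_{L^2}$, with $C$ independent of $t_0$. So $Y_\tau=0$ if $C\tau<1$, and the claim follows in finitely many steps.

In particular $1+\mathcal E$ is injective. As $\mathcal E$ is compact on $\dot H^{r-1}$, the operator $1+\mathcal E$ is invertible. By the claim its inverse is causal. We put $S_G=S_0(1+\mathcal E)^{-1}$.
\end{proof}

For a symmetric tensor $\Theta\in\dot H^r$, put
$$T(G,\Theta)=\Theta-S_G\dv_G\Theta\in\dot H^r.$$
This tensor is divergence free for $G$. It vanishes near $t=0$ if $\Theta$ does, and $T(\bar G,\bar E)=\bar E$.

A second source is needed when $g$ has Killing fields. For $\zeta\in\kil$, let $\Sigma(G,\zeta)=\Lie_YG$, where
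$$\dv_G\Lie_YG=0\ \text{ on }\Omega,\qquad (\Lie_YG)(\nu)=\zeta\ \text{ at }t=0,\qquad Y=0\ \text{ at }t=\delta.$$
This is a standard boundary value problem of linear elasticity, and it is uniquely solvable by Korn's inequality. The tensor $\Sigma(G,\zeta)\in H^r$ is linear in $\zeta$ and depends smoothly on $G$. Note that $\Sigma(\nu,\nu)=0$ at $t=0$.

\subsection{A boundary value problem}

Let
$$B(h)=-\dv_{\bar G}h+\tfrac12d\tr_{\bar G}h,\qquad \mathcal D_G\omega=\tfrac12\big(\Lie_\omega G-(\dv_G\omega)G\big).$$
We recall three standard facts, see \cite[Chapter~1]{Bes}. We have $\dv_G\mathcal D_G=\frac12(\Delta+\Ric)$. We have $B(\Lie_Y\bar G)=-(\Delta+\Ric)Y$. The linearization of $E(G)+\mathcal D_GB(G)$ at $\bar G$ has principal part $-\frac12\Delta\big(h-\frac12(\tr h)\bar G\big)$.

Let $G^\top$ and $K_G$ be the two fundamental forms of $M\times\{0\}$. Write $G^\top=e^{2u}g+G^\circ$, where $G^\circ$ is trace free for $g$. Define $\Phi=(\Phi_1,\dots,\Phi_4)$ by
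\begin{align*}
\Phi_1&=E(G)+\mathcal D_GB(G)-T(G,\Theta)-\Sigma(G,\zeta)&&\text{on }\Omega,\\
\Phi_2&=B(G)&&\text{on }\partial\Omega,\\
\Phi_3&=G^\circ&&\text{at }t=0,\\
\Phi_4&=2\sigma(K_G)+2\Lambda-e^{-2u}(\Scal_g-u)&&\text{at }t=0.
\end{align*}
Here $\sigma(K_G)$ is computed with $G^\top$. This is a smooth map from a neighbourhood of $(\bar G,\bar E,0)$ in $H^{r+2}\times\dot H^r\times\kil$ to $H^r\times H^{r+1/2}\times H^{r+3/2}\times H^{r+1/2}$. It vanishes at $(\bar G,\bar E,0)$. The Dirichlet condition $G^\top=g$ is not elliptic \cite{And}. The condition $\Phi_4=0$ replaces its trace part, and we will see that it implies $u=0$.

\begin{lem}\label{lem:elliptic}
At $(\bar G,\bar E,0)$, the range of $\partial_G\Phi$ is closed and has finite codimension.
\end{lem}

\begin{proof}
The derivative of $T$ with respect to $G$ is a compact operator, and that of $\Sigma$ is zero. Add at $t=\delta$ the linear boundary operators analogous to those given by $\Phi_3$ and $\Phi_4$. It suffices to show that the resulting problem is elliptic. The number of conditions on each boundary component is $(n+1)(n+2)/2$, which is the number of unknowns. So we have to check that the principal parts of the boundary conditions force a decaying solution $h=\hat h\,e^{i\xi\cdot x-t}$, $|\xi|=1$, to vanish.

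The third condition gives $\hat h_{ij}=2u\,\delta_{ij}$ for a number $u$. Put $\hat h_{0j}=v_j$ and $\hat h_{00}=a$. The equation $B(h)=0$ reads
$$v=i\big((2-n)u-\tfrac a2\big)\xi,\qquad i\xi\cdot v=\tfrac a2-nu.$$
Hence $u=0$ and $v=-ia\xi/2$. The principal part of the variation of the second fundamental form is
$$-\tfrac12(\partial_th_{ij}-\partial_ih_{0j}-\partial_jh_{0i}),$$
and its amplitude is $\frac a2\xi_i\xi_j$. The fourth condition gives $aP(K)(\xi,\xi)=0$. So $a=0$ by convexity, and $h=0$. The same computation applies at $t=\delta$.
\end{proof}

\begin{lem}\label{lem:onto}
At $(\bar G,\bar E,0)$, the differential of $\Phi$ is onto.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:elliptic} its range is closed. So it suffices to reach smooth data $(F,\omega_0,\gamma,z)$. We denote the variations of $G$ and $\Theta$ by $h$ and $\theta$, and linearizations by primes. Solve $\dv\mathcal D\omega=\dv F$ with $\omega=\omega_0$ on $\partial\Omega$. Then $F_1=F-\mathcal D\omega$ is smooth and divergence free. The linearized Bianchi identity is
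\begin{equation}\label{eq:bianchi}
\dv E'(h)=-\dv'(h)\bar E,
\end{equation}
and its right-hand side is flat for smooth $h$.

We first find $\zeta$ and a smooth $h$ such that $\Phi_3'(h)=\gamma$, $\Phi_4'(h)=z$, and
$$\theta:=E'(h)-\Sigma(\bar G,\zeta)-F_1$$
is flat. We take for $h$ a family $h_t$ of tensors on $M$, with $h_0=\gamma+2ug$ and $\partial_th_t|_{t=0}=-2D$. Let $\sigma'$ be the variation of $\sigma(K_G)$. By \eqref{eq:GC}, the conditions $\theta(\nu,\nu)=0$ and $\Phi_4'(h)=z$ at $t=0$ are
$$2\sigma'-\Scal'(h_0)=2F_1(\nu,\nu),\qquad 2\sigma'+(2\Scal_g+1)u=z.$$
Since $\Scal'(2ug)=-2(n-1)\Delta u-2u\Scal_g$, their difference is
$$-2(n-1)\Delta u+u=z-2F_1(\nu,\nu)-\Scal'(\gamma).$$
This determines $u$, hence $h_0$. The remaining scalar condition prescribes $\langle P(K),D\rangle$. By \eqref{eq:GC}, the condition $\theta(\nu,\cdot)|_{TM}=0$ has the form $\dv P(D)=\omega_1-\zeta$, with $\omega_1$ known. Take for $\zeta$ the orthogonal projection of $\omega_1$ on $\kil$. Then Lemma~\ref{lem:linear} gives $D$.

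The tangential part of $E'(h)$ is $\frac12P(\partial_t^2h)$, plus terms with fewer $t$-derivatives. So we can choose the higher Taylor coefficients of $h$ one after the other, and apply Borel's lemma, to make the tangential part of $\theta$ flat. By \eqref{eq:bianchi}, $\dv\theta$ is flat. Up to flat terms, this expresses $\partial_t\big(\theta(\partial_t,\cdot)\big)$ linearly in terms of $\theta(\partial_t,\cdot)$ and its tangential derivatives. As $\theta(\partial_t,\cdot)=0$ at $t=0$, it follows by induction that $\theta$ is flat.

Now replace $h$ by $h+\Lie_Y\bar G$, where $B(\Lie_Y\bar G)=\omega-B(h)$ and $Y=0$ on $\partial\Omega$. This does not change the variations of the two fundamental forms of the boundary. It changes $E'(h)$ by $\Lie_Y\bar E$, which is flat. So we may assume in addition that $B(h)=\omega$.

The flat tensor $\theta$ belongs to $\dot H^r$. By \eqref{eq:bianchi},
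$$T'(h,\theta)=\theta-S_{\bar G}\big(\dv\theta+\dv'(h)\bar E\big)=\theta.$$
Hence $\Phi_1'(h,\theta,\zeta)=F_1+\mathcal D\omega=F$ and $\Phi_2'(h)=\omega_0$.
\end{proof}

\subsection{Construction of the collar}

\begin{proof}[Proof of Proposition~\ref{prp:collar}]
By Lemmas~\ref{lem:elliptic} and~\ref{lem:onto} and by density, there is a finite dimensional space $\mathcal V\subset\dot H^r$ of tensors vanishing near $t=0$, such that the differential of $\Phi$ is still onto when restricted to $H^{r+2}\times\mathcal V\times\kil$. Take $\Theta_0$ close to $\bar E$ in $\dot H^r$ and vanishing near $t=0$. By the implicit function theorem, there is a zero $(G,\Theta,\zeta)$ of $\Phi$, close to $(\bar G,\bar E,0)$, with $\Theta\in\Theta_0+\mathcal V$. So $\Theta$ and $T(G,\Theta)$ vanish for $t<2\epsilon$, for some $\epsilon>0$.

Take the divergence of $\Phi_1=0$. We get $(\Delta+\Ric)B(G)=0$ for the metric $G$, and $B(G)=0$ on $\partial\Omega$. As $G$ is close to $\bar G$, this implies $B(G)=0$. Therefore
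$$E(G)=\Sigma(G,\zeta)\qquad\text{for }t<2\epsilon.$$

At $t=0$ we have $G^\top=e^{2u}g$ and $E(\nu,\nu)=0$. By \eqref{eq:GC} and $\Phi_4=0$, the scalar curvature of $e^{2u}g$ is $e^{-2u}(\Scal_g-u)$. In other words,
$$2(n-1)\Delta u+(n-1)(n-2)|\nabla u|^2=u.$$
By the maximum principle $u=0$, so $G^\top=g$. The second equation of \eqref{eq:GC} now reads $\zeta=-\dv P(K_G)$. The right-hand side is orthogonal to $\kil$, so $\zeta=0$. Hence $E(G)=0$ for $t<2\epsilon$.

On $M\times[0,2\epsilon)$, the metric $G$ solves $E(G)+\mathcal D_GB(G)=0$, with the boundary conditions $\Phi_2=\Phi_3=\Phi_4=0$. This problem has smooth coefficients. It is elliptic at $G$, because it is elliptic at $\bar G$ by the proof of Lemma~\ref{lem:elliptic}. By elliptic regularity \cite{ADN,Mor}, $G$ is smooth up to $t=0$. Finally, $K_G$ tends to $K$ when $\Theta_0$ tends to $\bar E$.
\end{proof}

\end{document}
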